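# The lower-tail large deviation rate function of ASEP

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the asymmetric simple exclusion process with step initial data, we prove that the probability of an atypically large current decays at speed $t^2$, and we compute the rate function. The result holds at every macroscopic position and for every partial asymmetry, with an error $O(t\log t)$ in the exponent. The derivative of the rate function is the Legendre transform of the reciprocal of an explicit Lambert series.

## 1. Introduction

### 1.1 The problem and previous results

Fix $q\in(0,1)$ and put $\eta=\log(1/q)$. Consider ASEP on $\mathbb Z$ with right jump rate $1/(1-q)$ and left jump rate $q/(1-q)$. Initially the particles occupy the negative integers. Let $h_t(x)$ be the number of particles at sites $\ge x$ at time $t$. Then $h_t(\lfloor vt\rfloor)/t\to\kappa_0(v)$, where
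$$\kappa_0(v)=\tfrac14(1-v)^2\quad(|v|\le1),\qquad \kappa_0(v)=\max(0,-v)\quad(|v|\ge1).$$
For $|v|<1$, the fluctuations of $-h_t$ are Tracy–Widom [TW]. The event $\{h_t\ge\kappa t\}$ with $\kappa>\kappa_0$ is therefore called the *lower tail*. Its probability is expected to be $\exp(-t^2\Phi+o(t^2))$.

The best previous results are as follows.

- For TASEP ($q=0$), Johansson [J] obtained the lower-tail rate function. Olla and Tsai [OT] studied the process-level problem.
- For ASEP, Das and Zhu [DZ] found the rate function of the opposite tail, which has speed $t$. They noted that the lower-tail rate function was known to exist only for TASEP. Tail bounds on the fluctuation scale are in [ACG].
- For the KPZ equation, the lower tail was found by Tsai [T] and by Cafasso and Claeys [CC].
- Das, Liao and Mucciconi proved lower-tail principles, with variational rate functions, for $q$-deformed polynuclear growth [DLM1] and for the stochastic six-vertex model [DLM2]. Cafasso, Mucciconi and Ruzza [CMR] made the first of these explicit.

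The ASEP problem is left open in [DLM2, §1.1], where two obstacles are identified. The known couplings with the six-vertex model do not control such rare events. Moreover, the determinantal process attached to ASEP, the discrete Laguerre ensemble, is not a log-gas. We prove that the ASEP rate function exists, and we compute it.

### 1.2 Results

For $\xi_1,\xi_2>0$ put $a=e^{-\xi_1}$, $b=e^{-\xi_2}$, $p=qab$, and
$$\gamma_l=\frac{1-q^l}{1-p^l},\qquad c=\sum_{l\ge1}\gamma_l\,(a^l+b^l),\qquad H(\xi_1,\xi_2)=\frac1c. \tag{1.1}$$
Let $\Omega=\{(\mu,\nu)\in(0,\infty)^2:\sqrt\mu+\sqrt\nu>1\}$. Proposition 3.1 shows that $\nabla H$ is a real-analytic diffeomorphism from $(0,\infty)^2$ onto $\Omega$. Define the Legendre transform
$$J(\mu,\nu)=\mu\xi_1+\nu\xi_2-H(\xi_1,\xi_2),\qquad\text{where }\nabla H(\xi_1,\xi_2)=(\mu,\nu),$$
and set $J=0$ on $(0,\infty)^2\setminus\Omega$. Finally, let
$$I(\mu,\nu)=\int_0^{\min(\mu,\nu)}J(\mu-u,\nu-u)\,du.$$

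For integers $m,n\ge1$ write $\Pi_t(m,n)=\mathbb P(h_t(n-m)\ge m)$. This is the probability that the $m$-th particle from the right has displacement at least $n$ at time $t$.

**Theorem 1.** For every $K\ge1$ there is $C=C(q,K)$ such that, for all $t\ge2$ and all integers $1\le m,n\le Kt$,
$$\left|\log\Pi_t(m,n)+t^2I\left(\tfrac mt,\tfrac nt\right)\right|\le C\,t\log t. \tag{1.2}$$
Moreover, uniformly for $(m/t,n/t)$ in compact subsets of $\Omega$,
$$\log\frac{\Pi_t(m+1,n+1)}{\Pi_t(m,n)}=-tJ\left(\tfrac mt,\tfrac nt\right)+O(\log t). \tag{1.3}$$

**Theorem 2.** For every $v\in\mathbb R$ and $\kappa>\kappa_0(v)$,
$$\lim_{t\to\infty}-\frac1{t^2}\log\mathbb P\big(h_t(\lfloor vt\rfloor)\ge\kappa t\big)=\Phi_v(\kappa):=\int_{\kappa_0(v)}^\kappa J(u,u+v)\,du.$$
The same limit holds for the event $h_t(\lfloor vt\rfloor)=\lceil\kappa t\rceil$. The function $\Phi_v$ is positive, strictly convex and real-analytic on $(\kappa_0(v),\infty)$. For $|v|<1$,
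$$\Phi_v(\kappa_0(v)+\delta)\sim\frac{4\delta^3}{3(1-v^2)^2}\qquad(\delta\downarrow0). \tag{1.4}$$
For the current through the origin,
$$\Phi_0(\kappa)=\int_{1/4}^\kappa\ \sup_{0<a<1}\left\{2u\log\frac1a-\left(2\sum_{l\ge1}\frac{(1-q^l)\,a^l}{1-q^la^{2l}}\right)^{-1}\right\}du. \tag{1.5}$$

Thus, for $|v|<1$, there is a third-order transition at the typical value and no further transition in the tail. The constant in (1.4) matches the Tracy–Widom tail $e^{-|x|^3/12}$. Setting $q=0$ in (1.5) gives the TASEP rate $\kappa^2\log(4\kappa)-\frac32\kappa^2+\frac12\kappa-\frac1{32}$.

### 1.3 Method

We use the main idea of Xu's analysis of the finite-temperature sine kernel [X], which has a precursor in [CC]. The logarithm of a Fermi factor is treated as a macroscopic external field and absorbed into a $g$-function. A gap opens beyond a critical curve, and this produces a third-order transition. For ASEP the Fermi factor comes from an identity of Borodin and Olshanski [BO], and the field is $\eta\min(y,s)$. As in [CMR], a piecewise linear field on a lattice leads to an elliptic $g$-function.

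We do not run a Riemann–Hilbert analysis with this $g$-function. Instead we discretize its density to obtain an entire function, a classical device in weighted approximation (see [ST]). Lagrange interpolation and the min–max principle then locate individual eigenvalues of a positive operator up to powers of $t$. These eigenvalues control the tail directly, so the log-concavity and deconvolution steps of [DLM1, DLM2] are not needed.

**Conventions.** Constants $C$, and constants implied by $O(\cdot)$, depend only on $q$ and $K$. Since $t\ge2$, they can be absorbed into powers of $t$. Constants implied by $O_*(\cdot)$ may depend on all fixed parameters, including $t$. Square roots are principal.

## 2. Reduction to eigenvalues

Exchanging particles and holes and reflecting $x\mapsto-1-x$ preserves the process. Hence $h_t(x)$ has the law of $h_t(-x)-x$, and $\Pi_t(m,n)=\Pi_t(n,m)$. The functions $H,J,I$ are also symmetric. We may therefore assume $\alpha:=n-m\ge0$.

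Put
$$\omega(du)=\frac{u^\alpha e^{-u}}{\alpha!}\,du,\qquad W(j)=\binom{j+\alpha}{\alpha},\qquad M_z(u)=\sum_{i\ge0}\binom zi\frac{\alpha!\,(-u)^i}{(\alpha+i)!}.$$
The functions $\sqrt{W(j)}\,M_j$, $j\in\mathbb Z_{\ge0}$, are the orthonormal Laguerre polynomials for $\omega$ on $(0,\infty)$. So the transform
$$f\mapsto F,\qquad F(j)=\int fM_j\,d\omega,$$
is unitary from $L^2(\omega)$ onto $\ell^2(W)$, whose norm is $\|F\|^2=\sum_jW(j)|F(j)|^2$.

Let $\mathcal H_t$ be the image of the functions supported in $[0,t]$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of the quadratic form
$$\mathcal Q(F)=\sum_{j\ge0}q^jW(j)|F(j)|^2$$
on $\mathcal H_t$. By min–max, $\lambda_k\le q^{k-1}$, and $\lambda_k$ is nondecreasing in $t$.

Our only input about ASEP is the following identity.

**Theorem** (Borodin–Olshanski [BO, Theorem 10.2]). Let $\mathcal Z$ be the determinantal process on $\mathbb Z_{\ge0}$ with kernel $\sqrt{W(i)W(j)}\int_t^\infty M_iM_j\,d\omega$. For $\zeta>0$,
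$$\mathbb E\prod_{i\ge0}\frac1{1+\zeta q^{h_t(\alpha)+i}}=\mathbb E\prod_{j\in\mathcal Z}\frac1{1+\zeta q^j}. \tag{2.1}$$

In [BO] the jump rates are $1$ and $q$, so their $(1-q)t$ is our $t$.

**Lemma 2.1.** Let $\sigma_m$ be the $m$-th elementary symmetric function of $(\lambda_k)$, and let $B_m=q^{-m(m-1)/2}\sigma_m$. For $m\ge1$,
$$B_m\prod_{i\ge1}(1-q^i)\le\mathbb P(h_t(\alpha)\ge m)\le B_m, \tag{2.2}$$
$$\frac{\lambda_m}m\le q^{m-1}\frac{B_m}{B_{m-1}}\le\sum_{k\ge m}\lambda_k. \tag{2.3}$$

*Proof.* Write $h=h_t(\alpha)$. The complement of $\mathcal Z$ is determinantal, with kernel the projection onto $\mathcal H_t$. Multiplying (2.1) by $\prod_{j\ge0}(1+\zeta q^j)$ therefore gives
$$\mathbb E\prod_{i=0}^{h-1}(1+\zeta q^i)=\mathbb E\prod_{j\notin\mathcal Z}(1+\zeta q^j)=\prod_{k\ge1}(1+\zeta\lambda_k).$$
By the $q$-binomial theorem, $B_m=\mathbb E\binom hm_q$. The Gaussian binomial vanishes for $h<m$. For $h\ge m$ it equals $\prod_{i=1}^m\frac{1-q^{h-m+i}}{1-q^i}$, which lies between $1$ and $\prod_{i\ge1}(1-q^i)^{-1}$. This proves (2.2).

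The middle term of (2.3) is $\sigma_m/\sigma_{m-1}$. Every set of $m-1$ indices omits some index $\le m$, so $m\sigma_m\ge\lambda_m\sigma_{m-1}$. The largest index in a set of $m$ indices is at least $m$, which gives the upper bound. ∎

We need a Paley–Wiener description of $\mathcal H_t$.

**Lemma 2.2.**

(a) Every $F\in\mathcal H_t$ extends to an entire function satisfying $F(z)=O_*\big(|z|^{-\alpha/2}e^{2\operatorname{Re}\sqrt{-tz}}\big)$ for $|z|\ge4t$.

(b) If $F$ is entire, $\|F\|<\infty$, and $\log|F(z)|\le(2+o(1))\sqrt{t|z|}$ as $z\to\infty$, then $F\in\mathcal H_t$.

*Proof.* (a) Take $F(z)=\int_0^tfM_z\,d\omega$. Expanding in powers of $1/\tau$ shows that
$$\frac{u^\alpha M_z(u)}{\alpha!}=\frac1{2\pi i}\oint e^{u\tau}(1-1/\tau)^z\,\tau^{-\alpha-1}\,d\tau$$
over any circle $|\tau|=R>1$. Choose $\tau=\sqrt{-z/u}\,e^{i\psi}$, so that $|\tau|\ge2$. Then
$$|z\log(1-1/\tau)+z/\tau|\le u,\qquad u\tau-z/\tau=2\sqrt{-uz}\cos\psi.$$
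The contour integral is thus at most $e^u(u/|z|)^{\alpha/2}e^{2\operatorname{Re}\sqrt{-tz}}$ in modulus. Integrating against $|f(u)|e^{-u}\,du$ on $[0,t]$ proves (a).

(b) On $\mathbb Z_{\ge0}$, $F$ is the transform of some $f\in L^2(\omega)$. Its $k$-th forward difference at $0$ equals
$$\frac{(-1)^k\alpha!}{(\alpha+k)!}\int u^kf\,d\omega=\frac{k!}{2\pi i}\oint\frac{F(z)\,dz}{z(z-1)\cdots(z-k)}.$$
For large $k$ use the circle $|z|=k^2/t$. The right side is then at most $k!\,e^{(2+o(1))k}(k^2/t-k)^{-k}$ in modulus. By Stirling's formula, $\limsup_k|\int u^kf\,d\omega|^{1/k}\le t$.

The Fourier transform of $f\omega$ is holomorphic near $\mathbb R$. By the moment bound it extends to an entire function of exponential type at most $t$. The Paley–Wiener theorem shows that $f$ is supported in $[0,t]$. ∎

## 3. Elliptic functions and the map $\nabla H$

In this section $a,b\in(0,1)$ and $t>0$ are arbitrary. We *define* real numbers
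$$(m,n)=t\nabla H,\qquad \alpha=n-m,\qquad A=t/c^2.$$
Thus $m=A\,a\,\partial_ac$ and $n=A\,b\,\partial_bc$. Differentiating (1.1), with $p=qab$, gives
$$m=A\sum_{l\ge1}l\gamma_l\frac{a^l+p^lb^l}{1-p^l},\qquad n=A\sum_{l\ge1}l\gamma_l\frac{b^l+p^la^l}{1-p^l},\qquad \alpha=A\sum_{l\ge1}l\gamma_l(b^l-a^l). \tag{3.1}$$

### 3.1 The functions $Y$ and $G$

Write $D=z\,d/dz$, and set
$$\theta(z)=\prod_{j\ge0}(1-p^jz)(1-p^{j+1}/z),\qquad Z=-D\log\theta,\qquad P=DZ=\sum_{j\in\mathbb Z}\frac{p^jz}{(1-p^jz)^2}.$$
From $\theta(p/z)=\theta(z)$ and $\theta(pz)=-\theta(z)/z$ we get
$$Z(p/z)=-Z(z),\qquad Z(pz)=Z(z)+1,\qquad P(pz)=P(1/z)=P(z).$$
For $p<|z|<1$,
$$Z(z)=\sum_{l\ge1}\frac{z^l-(p/z)^l}{1-p^l},\qquad P(z)=\sum_{l\ge1}l\,\frac{z^l+(p/z)^l}{1-p^l}. \tag{3.2}$$
Up to an additive constant, $P(e^u)$ is the Weierstrass function with periods $2\pi i$ and $\log p$. We call a meromorphic function on $\mathbb C^*$ *elliptic* if it is invariant under $z\mapsto pz$. Residues are taken in the variable $u=\log z$.

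Define
$$Y(z)=A\big(P(a)-P(z)\big),\qquad w(z)=\frac{\theta(a/z)\,\theta(b)}{\theta(a)\,\theta(bz)}.$$
By (3.1) and (3.2), $\alpha=A(P(b)-P(a))$. Hence $Y(a)=0$ and $Y(1/b)=-\alpha$. Also
$$w(1)=1,\qquad w(pz)=\frac{w(z)}q,\qquad w(z)w(1/z)=\frac{Y(z)}{Y(z)+\alpha}. \tag{3.3}$$
The last identity holds because both sides are elliptic, have the same divisor, and equal $1$ at $z=1$.

Pairing the factors of the theta products writes $w$ as a product, over $j\in\mathbb Z$, of positive multiples of $(z-ap^j)/(z-qap^j)$. For $\operatorname{Im}z>0$, the argument of such a factor is the angle subtended at $z$ by the interval $p^j[qa,a]$. These intervals are disjoint because $p<q$.

So $G=\log w$, normalized by $G(1)=0$, is holomorphic on $\mathbb C^*$ minus these intervals, and is real on the rest of the real axis. It satisfies
$$0<\operatorname{Im}G(z)<\pi\qquad(\operatorname{Im}z>0), \tag{3.4}$$
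and $\operatorname{Im}G=\pi$ on the upper side of each interval.

The function $DG(z)=Z(a/z)+Z(bz)$ is elliptic. Modulo $p^{\mathbb Z}$ its only poles are simple, at $a$ and $1/b$, with residues $1$ and $-1$. By (3.2),
$$DG(z)=\sum_{l\ge1}\gamma_l(a^lz^{-l}+b^lz^l)\qquad(a<|z|<1/b). \tag{3.5}$$
As $u\to0$, therefore,
$$Y(e^u)=-\frac A{u^2}+O_*(1),\qquad G(e^u)=cu+\frac\alpha{2A}u^2+O_*(u^3). \tag{3.6}$$
Let $\langle\cdot\rangle$ denote the mean over a circle $|z|=R$ with $a<R<1$. Multiplying the series (3.2) and (3.5), and comparing with (3.1), gives
$$\langle Y\,DG\rangle=-m. \tag{3.7}$$

We also need the signs
$$DG<0\ \text{ on }(-\infty,0)\cup(qa,a),\qquad DG>0\ \text{ on }(a,1/b). \tag{3.8}$$
For $z<0$ or $a<z<1/b$, we have
$$DG(z)=Z(bz)-Z(qbz)=\int_q^1P(\tau bz)\frac{d\tau}\tau.$$
The path meets no pole, and $P$ has the sign of its real argument. For $qa<z<a$, we have $DG(z)=Z(bz)-Z(z/a)-1$. This is negative because $p<bz<z/a<1$ and $Z$ increases on $(p,1)$. This proves (3.8). Since $qa=p/b$, periodicity shows that $DG$ has no real zeros.

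### 3.2 The Legendre map

**Proposition 3.1.** The map $\nabla H$ is a real-analytic diffeomorphism from $(0,\infty)^2$ onto $\Omega$. The function $J$ is continuous on $(0,\infty)^2$, nondecreasing in each variable, and positive on $\Omega$.

*Proof.* Take $t=1$.

*The image lies in $\Omega$.* The sequence $\gamma_l\in(0,1)$ is increasing, because $p<q$ and $x/(e^x-1)$ is decreasing. Hence $\gamma_i\gamma_j\le\gamma_{i+j}$, and
$$\Big(\sum_l\gamma_la^l\Big)^2\le\sum_l(l-1)\gamma_la^l<c^2m.$$
The same holds with $b,n$ in place of $a,m$. Adding square roots gives $\sqrt m+\sqrt n>1$.

*The map is proper.* Let $(a,b)$ converge to a boundary point of the unit square. Since $\gamma_l=1+O(q^l)$, formulas (1.1) and (3.1) give
$$c=\frac1{1-a}+\frac1{1-b}+O(1),\qquad c\sqrt m=\frac1{1-a}+O(1),\qquad c\sqrt n=\frac1{1-b}+O(1).$$
If $\max(a,b)\to1$, then $\sqrt m+\sqrt n\to1$. In this case also $\min(m,n)\to0$, unless $(a,b)\to(1,1)$.

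Otherwise $m\asymp a/(a+b)^2$ and $n\asymp b/(a+b)^2$ along the sequence. Then $m+n\to\infty$ if both $a$ and $b$ tend to $0$, and $\min(m,n)\to0$ if only one does. In all cases $(m,n)$ leaves every compact subset of $\Omega$.

*The differential is injective.* Let a dot denote the derivative, at fixed $z$, in a parameter direction $(\dot a,\dot b)$ for which $\dot m=\dot n=0$. Then $\dot G=\dot w/w$ is meromorphic on $\mathbb C^*$. Differentiating $Y(pz)=Y(z)$ and $w(pz)=w(z)/q$ gives
$$\dot Y(pz)=\dot Y(z)-\frac{\dot p}p\,DY(z),\qquad \dot G(pz)=\dot G(z)-\frac{\dot p}p\,DG(z).$$
So $T=\dot G\,DY-\dot Y\,DG$ is elliptic.

At $a$ and $1/b$, $T$ has at most simple poles. The residues are the total parameter derivatives of $-Y(a)=0$ and of $Y(1/b)=-\alpha$, so both vanish. At $z=1$, (3.6) gives
$$T(e^u)=\frac{2A\dot c+\dot Ac}{u^2}+\frac{\dot\alpha}u+O_*(1).$$
This is bounded, because $Ac^2=1$ and $\dot\alpha=0$. Thus $T$ is constant. Integration by parts and (3.7) give $\langle T\rangle=\dot m=0$, so $T\equiv0$.

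Now put $X=\dot Y/DY=\dot G/DG$. All zeros and poles of $DY$ are real, so the first expression is holomorphic off the real axis. The second is holomorphic at every nonzero real point. Indeed, $DG$ has no real zeros, and $\dot G$ has at most simple poles, all at poles of $DG$.

So $X$ is holomorphic on $\mathbb C^*$, and $X(pz)=X(z)-\dot p/p$. Its Laurent series must be constant, and $X(1)=0$ by (3.6). Hence $\dot G\equiv0$. The residues of $\dot G$ at $a$ and $1/b$ are $-\dot a/a$ and $-\dot b/b$, so $\dot a=\dot b=0$.

*Conclusion.* A proper local diffeomorphism into the connected set $\Omega$ is a covering. Since $\Omega$ is simply connected, $\nabla H$ is a diffeomorphism. It is real-analytic because $H$ is.

On $\Omega$ we have $\nabla J=(\xi_1,\xi_2)$, which has positive entries. Suppose $(\mu,\nu)\in\Omega$ approaches a point of the curve $\sqrt\mu+\sqrt\nu=1$ with positive coordinates. The properness argument shows that $(a,b)\to(1,1)$, so $J\to0$. The assertions about $J$ follow. ∎

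## 4. The $g$-function

In Sections 4 and 5, fix $t\ge2$ and integers $1\le m\le n\le Kt$ with $\sqrt m+\sqrt n>\sqrt t$. Choose $a,b$ so that $t\nabla H=(m,n)$. By (3.1), $a\le b$, and so $qa<\sqrt p$.

Put
$$e_1=Y(\sqrt p),\qquad e_2=Y(-\sqrt p),\qquad e_3=Y(-1).$$
We use the standard mapping properties of the Weierstrass function of a rectangular lattice. We have $e_1<e_2<e_3$, and $Y$ maps the annulus $\sqrt p<|z|<1$ conformally onto $\mathbb C\setminus([e_1,e_2]\cup[e_3,\infty))$. Under this map:

- the inner circle corresponds to $[e_1,e_2]$, and the outer circle to $[e_3,\infty]$;
- $(\sqrt p,1)$ corresponds to $(-\infty,e_1)$, and $(-1,-\sqrt p)$ to the gap $(e_2,e_3)$;
- the lower half of the annulus corresponds to the upper half-plane.

Also $e_1\ge0$, since the minimum of $P$ on $(p,1)$ is at $\sqrt p$.

Define $g(Y(z))=G(z)$ and $\rho(y)=-\pi^{-1}\operatorname{Im}g(y+i0)$. By (3.4), $0\le\rho\le1$. The density $\rho$ vanishes on $(-\infty,0)$ and on $(e_2,e_3)$. On $(0,e_1)$ it equals $1$ if $a>\sqrt p$, and $0$ if $a<\sqrt p$. If $a=\sqrt p$, then $e_1=0$.

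By (3.6),
$$g(y)=-\sqrt{t/(-y)}-\frac\alpha{2y}+O_*(|y|^{-3/2})\qquad(y\to\infty).$$
The Herglotz representation therefore reads $g(y)=\int_0^\infty\rho(x)(y-x)^{-1}dx$. Define the continuous function
$$L(y)=\int_0^\infty\log\frac{|x-y|}{x+1}\,\rho(x)\,dx,\qquad y\in\mathbb C.$$
It is the real part of a primitive of $g$, so
$$L(y)=2\operatorname{Re}\sqrt{-ty}-\frac\alpha2\log|y|+O_*(1)\qquad(y\to\infty). \tag{4.1}$$

Define $s$ by
$$q^s=q^m e^{-tJ(m/t,\,n/t)}. \tag{4.2}$$
For $y\ge0$ put
$$V(y)=2L(y)+\int_0^y\log\Big(1+\frac\alpha x\Big)dx,\qquad U(y)=V(y)-\eta\min(y,s)-\ell,$$
where the constant $\ell$ is chosen so that $U(e_1)=0$.

**Proposition 4.1.**

(i) $\int_0^{e_2}\rho=m$, and $e_2<s<e_3$.

(ii) $U=0$ on $[e_1,e_2]\cup[e_3,\infty)$. Almost everywhere on $[0,\infty)$, $U\ge0$ where $\rho>0$, and $U\le0$ where $\rho<1$.

(iii) $e_3\le Ct$, and $\rho(y)=\pi^{-1}\sqrt{t/y}+O(t/y)$ for $y>0$.

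*Proof. The mass.* A circle $|z|=R$ with $\max(a,\sqrt p)<R<1$ is mapped to a positively oriented curve. This curve encloses exactly the part of the support of $\rho$ lying in $[0,e_2]$. By (3.7), the mass of that part is
$$\frac1{2\pi i}\oint g\,dy=\langle G\,DY\rangle=-\langle Y\,DG\rangle=m.$$

*The slope of $V$.* For $y=Y(z)>0$, (3.3) gives
$$V'(y)=2\log|w(z)|+\log(1+\alpha/y)=\log|w(z)|-\log|w(1/z)|.$$
On the outer circle $1/z=\bar z$, and on the inner circle $1/z=\bar z/p$. Hence $V'=0$ on $(e_3,\infty)$, and $V'=\eta$ on $(e_1,e_2)$. For real $z$,
$$\frac{d\,V'(Y(z))}{d\log|z|}=DG(z)+DG(1/z)=DG(z)+DG(p/z). \tag{4.3}$$
By (3.8), $V'$ decreases strictly from $\eta$ to $0$ across the gap.

As $y$ decreases from $e_1$ to $0$, $z$ increases from $\sqrt p$ to $\max(a,p/a)$. There are two cases.

- If $a>\sqrt p$, then $z$ and $p/z$ lie in $(p/a,a)\subset(qa,a)$. By (3.8) and (4.3), $V'<\eta$ on $(0,e_1)$.
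- If $a<\sqrt p$, they lie in $(a,p/a)\subset(a,1/b)$. Then $V'>\eta$ on $(0,e_1)$.

*The value of $s$.* Put $s_*=e_2+\eta^{-1}\int_{e_2}^{e_3}V'\,dy$, which lies in $(e_2,e_3)$. We show that $s_*=s$. Integration by parts, (4.3) and $Y(1/z)=Y(z)$ give
$$\eta s_*=-\int_{e_2}^{e_3}y\,dV'(y)=-\int_{\log\sqrt p}^{-\log\sqrt p}(Y\,DG)(-e^\tau)\,d\tau.$$
The elliptic function $Y\,DG$ is regular at $a$. It has residue $\alpha$ at $1/b$, and principal part $-Ac/u^2-\alpha/u$ at $z=1$. Comparing poles, and fixing the constant by (3.7), we obtain
$$Y\,DG=-Ac\,P(z)+\alpha\big(Z(z)-Z(bz)\big)-m.$$
Over the period above, $P$ integrates to $-1$, because $Z(z/p)=Z(z)-1$. The function $Z(z)-Z(bz)$ integrates to $\log b$, because $\theta(bz)/\theta(z)$ is multiplied by $b$ under $z\mapsto z/p$. Therefore
$$\eta s_*=-Ac-\alpha\log b-m\log p=\eta m+m\xi_1+n\xi_2-tH=\eta s.$$
This completes (i).

*The signs of $U$.* We have $U=0$ on $[e_1,e_2]$. The identity $s=s_*$ says that $U(e_3)=U(e_2)$, so $U=0$ on $[e_3,\infty)$ as well. On the gap, $U$ decreases up to $s$ and then increases, so $U<0$ there. On $(0,e_1)$, the two cases above give $U>0$ when $\rho=1$ and $U<0$ when $\rho=0$. This proves (ii).

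*Uniform bounds.* By (3.1),
$$Ac\le A\sum_ll\gamma_l(a^l+b^l)\le m+n\le2Kt. \tag{4.4}$$
Hence $A=(Ac)^2/t=O(t)$. Since $\gamma_l\ge1-q$, (3.2) and (4.4) also give $AP(a)=O(t)$.

For $0<\psi\le\pi$, the defining series gives $P(e^{i\psi})=-\psi^{-2}+O(1)$, because $p\le q$. So $y=Y(e^{i\psi})$ satisfies $y=y'+O(t)$, where $y'=A/\psi^2$. Taking $\psi=\pi$ gives $e_3=O(t)$.

By (3.5), (4.4) and $|\sin x-x|\le x^2$,
$$\pi\rho(y)=\sum_l\gamma_l(a^l+b^l)\frac{\sin l\psi}l=c\psi+O\Big(\frac{t\psi^2}A\Big)=\sqrt{t/y'}+O(t/y').$$
This proves (iii) for $y\ge Ct$ with $C$ large. For $y\le Ct$ it follows from $0\le\rho\le1$. ∎

## 5. Locating the eigenvalues

**Proposition 5.1.** With $s$ given by (4.2),
$$\lambda_m\ge t^{-C}q^s,\qquad\sum_{k>m}\lambda_k\le t^Cq^s.$$

The proof occupies this section. We use the weight $W_s(j)=q^{\min(j,s)}W(j)$. The variable $z$ now ranges over the plane containing the support of $\rho$.

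### Step 1: discretizing $\rho$

Let $N(y)=\int_0^y\rho$, and set
$$S=\{j\in\mathbb Z_{\ge0}:\lfloor N(j+1)\rfloor>\lfloor N(j)\rfloor\}.$$
Since $0\le\rho\le1$, the counting function $N_S(y)=\#(S\cap[0,y))$ equals $\lfloor N(\lceil y\rceil)\rfloor$. In particular, $|N_S-N|\le1$.

We have $N=m$ on $[e_2,e_3]$, and $N(y)<m+1$ for $y<e_3+1$. So the first $m$ points of $S$ are less than $e_2$, and all the others are at least $e_3$. Let $S_0=S\cap[0,s)$ be the set of the first $m$ points.

Since $N(y)=O_*(\sqrt y)$, the product
$$E(z)=e^{-\ell/2}\prod_{x\in S}\frac{x-z}{x+1}$$
defines an entire function. For a function $F$ with simple zeros, write $F^\flat(z)=F'(z)$ if $F(z)=0$, and $F^\flat(z)=F(z)$ otherwise. We claim that
$$\log|E^\flat(z)|=L(z)-\ell/2+O(\log(2+|z|)) \tag{5.1}$$
whenever $z\in\mathbb Z_{\ge0}$ or $\operatorname{dist}(z,\mathbb Z_{\ge0})\ge\frac12$.

To see this, let $f(y)=\log\big(\max(|y-z|,\tfrac12)/(y+1)\big)$. Up to $O(1)$, the sum $\sum_{x\in S}f(x)$ equals $\log|E^\flat(z)|+\ell/2$, and $\int f\rho$ equals $L(z)$. The difference between the sum and the integral is $-\int(N_S-N)f'$, which is at most $\int_0^\infty|f'|$ in modulus. The interval $[0,2|z|+2]$ contributes $O(\log(2+|z|))$. Beyond it $|f'(y)|\le2(|z|+1)/y^2$, which contributes at most $1$. This proves (5.1).

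By monotonicity of the integrand, $\log W(j)=\sum_{i=1}^j\log(1+\alpha/i)$ differs from $\int_0^j\log(1+\alpha/x)\,dx$ by at most $1+\log(1+\alpha)$.

Also, $U$ oscillates by $O(\log(t+j))$ on $[j,j+1]$. For the term $L$, use $\rho\le1$ on $[0,2(t+j)]$ and Proposition 4.1(iii) beyond. The other terms oscillate by $O(\log t)$. Consequently,
$$\log\big(W_s(j)E^\flat(j)^2\big)=U(y)+O(\log(t+j))\qquad\text{for every }y\in[j,j+1].$$

If $j\in S$, then $\rho>0$ on a subset of $[j,j+1]$ of positive measure. If $j\notin S$, then $\rho<1$ on such a subset. Proposition 4.1(ii) therefore gives a constant $C_1=C_1(q,K)>0$ such that, for integers $j\ge0$,
$$W_s(j)E^\flat(j)^2\le(t+j)^{C_1}\qquad\text{if }j\notin S\text{ or }j\ge e_3, \tag{5.2}$$
$$W_s(j)E^\flat(j)^2\ge(t+j)^{-C_1}\qquad\text{if }j\in S\text{ or }j\ge e_3. \tag{5.3}$$
By (4.1) and (5.1), we may also assume that
$$R^{-C_1}\le|E(z)|\,R^{\alpha/2}e^{-2\operatorname{Re}\sqrt{-tz}}\le R^{C_1}\qquad(|z|=R) \tag{5.4}$$
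for all sufficiently large $R\in\mathbb N+\frac12$. The threshold for $R$ may depend on $t,m,n$.

### Step 2: adding or removing a bounded number of zeros

Let $r=\lceil C_1\rceil+1$. By Proposition 4.1(iii), the $\rho$-mass of $[Mt,2Mt]$ is
$$\tfrac2\pi(\sqrt2-1)\sqrt M\,t+O(t),$$
uniformly in $M\ge1$. Fix $M=M(q,K)$ so large that $Mt>e_3$, and that $[Mt,2Mt]$ contains at least $r$ points of $S$ and at least $r$ integers outside $S$.

Let $Q$ be any monic polynomial of degree $r$ with distinct integer roots in $[Mt,2Mt]$. Then
$$t^{-C}(t+j)^r\le|Q^\flat(j)|\le C(t+j)^r\qquad(j\in\mathbb Z_{\ge0}). \tag{5.5}$$
Indeed, each root $d$ contributes the factor $\max(|j-d|,1)$. This factor lies between $(t+j)/(Ct)$ and $C(t+j)$.

### Step 3: the lower bound

Choose the roots of $Q$ in $S$, and put $E_-=E/Q$. By (5.2), (5.3) and (5.5),
$$W_s(j)E_-(j)^2\le t^C(t+j)^{-2}\quad(j\ge0),\qquad W_s(x)E_-'(x)^2\ge t^{-C}\quad(x\in S_0).$$
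For $x\in S_0$ define the entire function
$$F_x(z)=\frac{E_-(z)}{E_-'(x)(z-x)}.$$
Then $F_x(x')=\delta_{xx'}$ for $x'\in S_0$, and
$$\sum_jW_s(j)F_x(j)^2\le t^CW_s(x).$$
In particular $\|F_x\|<\infty$, since $q^sW\le W_s$. By (5.4), the maximum principle and Lemma 2.2(b), $F_x\in\mathcal H_t$.

Every $F$ in the $m$-dimensional span of the $F_x$ equals $\sum_{x\in S_0}F(x)F_x$. By Cauchy–Schwarz,
$$q^s\|F\|^2\le\sum_jW_s(j)|F(j)|^2\le m\,t^C\sum_{x\in S_0}W_s(x)|F(x)|^2\le m\,t^C\mathcal Q(F).$$
The last step uses $W_s(x)=q^xW(x)$ for $x<s$. Since $m\le Kt$, the min–max principle gives $\lambda_m\ge t^{-C}q^s$.

### Step 4: the upper bound

Now choose the roots of $Q$ outside $S$, and put $E_+=EQ$. Its zeros are simple and form a set $S_0\cup S_1$, with $S_1\subset[e_3,\infty)$. By (5.2), (5.3) and (5.5),
$$W_s(j)E_+(j)^2\le t^C\quad(0\le j<s),\qquad W_s(x)E_+'(x)^2\ge t^{-C}(t+x)^2\quad(x\in S_1). \tag{5.6}$$

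Let $F\in\mathcal H_t$ vanish on $S_0$, and extend it as in Lemma 2.2(a). By (5.4) and $r>C_1$, the ratio $F/E_+$ tends to $0$ uniformly on the circles $|z|=R\in\mathbb N+\frac12$ as $R\to\infty$.

Take an integer $0\le j<s$ outside $S_0$. The residue theorem, applied to $F(z)/(E_+(z)(z-j))$, gives
$$F(j)=E_+(j)\sum_{x\in S_1}\frac{F(x)}{E_+'(x)(j-x)}.$$
By Cauchy–Schwarz and (5.6),
$$W_s(j)|F(j)|^2\le t^C\sum_{x\in S_1}W_s(x)|F(x)|^2\le t^Cq^s\|F\|^2.$$
Since $s\le Ct$, it follows that
$$\mathcal Q(F)\le\sum_{j<s}W_s(j)|F(j)|^2+q^s\|F\|^2\le t^Cq^s\|F\|^2.$$
These $F$ form a subspace of codimension at most $m$. Hence $\lambda_{m+1}\le t^Cq^s$.

Finally, for $k>m$ use $\lambda_k\le\lambda_{m+1}$ when $k\le s+1$, and $\lambda_k\le q^{k-1}$ otherwise. This gives $\sum_{k>m}\lambda_k\le t^Cq^s$ and proves Proposition 5.1. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Let $\alpha=n-m\ge0$. Put $J_k=tJ(k/t,(k+\alpha)/t)$ for $k\ge1$, and $J_0=0$. We claim that
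$$\lambda_k\ge t^{-C}q^ke^{-J_k}\quad(1\le k\le m),\qquad\sum_{i>k}\lambda_i\le t^Cq^ke^{-J_k}\quad(0\le k\le m). \tag{6.1}$$
When $k\ge1$ and $\sqrt k+\sqrt{k+\alpha}>\sqrt t$, this is Proposition 5.1. In the remaining cases $J_k=0$, and the upper bound follows from $\lambda_i\le q^{i-1}$.

For the remaining lower bounds, put $t_*=(\sqrt k+\sqrt{k+\alpha})^2$. Then $4\le t_*\le t$ and $k+\alpha<t_*$. Apply Proposition 5.1, with $K=1$, at times $t'\uparrow t_*$. Since $\lambda_k$ is nondecreasing in time and $J$ is continuous, we obtain
$$\lambda_k\ge t_*^{-C}q^k\ge t^{-C}q^k.$$
This proves (6.1).

Inserting (6.1) into (2.3) gives
$$-J_k-C\log t\le\log\frac{B_k}{B_{k-1}}\le-J_{k-1}+C\log t\qquad(1\le k\le m). \tag{6.2}$$
We sum over $k$, using $B_0=1$. By monotonicity of $J$,
$$\sum_{k=0}^{m-1}J_k\le t^2I\left(\tfrac mt,\tfrac nt\right)\le\sum_{k=1}^mJ_k.$$
The two sums differ by $J_m\le tJ(K,K)$. Hence $\log B_m=-t^2I(m/t,n/t)+O(t\log t)$, and (2.2) yields (1.2).

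For (1.3), enlarge $K$ and apply (6.2) with $k=m+1$, together with (2.2). On compact subsets of $\Omega$ we have $J_{m+1}-J_m=O(1)$, because $J$ is smooth there. ∎

### Proof of Theorem 2

Take $m=\lceil\kappa t\rceil$ and $n=m+\lfloor vt\rfloor$. Then $(m/t,n/t)\to(\kappa,\kappa+v)\in\Omega$. The function $I$ is continuous by dominated convergence, and $I(\kappa,\kappa+v)=\Phi_v(\kappa)$. So (1.2) gives the tail limit. By (1.3), $\Pi_t(m+1,n+1)/\Pi_t(m,n)\to0$, which gives the same limit for the point probability.

By Proposition 3.1, $\Phi_v$ is positive and real-analytic, and $\Phi_v''=\xi_1+\xi_2>0$.

To prove (1.4), write
$$c=\frac1{e^{\xi_1}-1}+\frac1{e^{\xi_2}-1}-\sum_{l\ge1}\frac{q^l-p^l}{1-p^l}(a^l+b^l)=\frac1{\xi_1}+\frac1{\xi_2}-1+\mathcal R(\xi),$$
where $\mathcal R$ is analytic near $\xi=0$ and $\mathcal R(0)=0$. As $\xi\to0$, the point $(\mu,\nu)=-c^{-2}\nabla c$ therefore satisfies
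$$\sqrt\mu+\sqrt\nu-1=\frac{1+o(1)}c,\qquad J(\mu,\nu)=\frac{-\xi\cdot\nabla c-c}{c^2}=\frac{1+o(1)}{c^2}.$$
For $|v|<1$, take $(\mu,\nu)=(\kappa_0+\delta,\kappa_0+\delta+v)$ and let $\delta\downarrow0$. Then $\xi\to0$, by the proof of Proposition 3.1, and $\sqrt\mu+\sqrt\nu-1\sim2\delta/(1-v^2)$. Hence $J\sim4\delta^2/(1-v^2)^2$. Integrating gives (1.4).

Finally, by symmetry and injectivity, $\nabla H$ maps the diagonal bijectively onto $\{(u,u):u>\frac14\}$. Thus $\frac d{d\xi}H(\xi,\xi)$ is a continuous bijection from $(0,\infty)$ onto $(\frac12,\infty)$. It tends to $\infty$ as $\xi\to\infty$, so it is increasing. Therefore $H(\xi,\xi)$ is convex, and
$$J(u,u)=\sup_{\xi>0}\{2u\xi-H(\xi,\xi)\}\qquad(u>\tfrac14).$$
This is (1.5). ∎
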